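# The degree of the generalized Verschiebung in every rank

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $X$ be a smooth projective connected curve of genus $g\ge2$ over an algebraically closed field of characteristic $p>0$. Let $F:X\to X'$ be the relative Frobenius. For a line bundle $\Lambda$ of degree $d$ on $X'$, pull-back induces the *generalized Verschiebung*
$$\mathrm{Ver}:SU_{X'}(r,\Lambda)\dashrightarrow SU_X(r,F^*\Lambda)$$
between moduli spaces of rank $r$ bundles with fixed determinant. We put $\deg \mathrm{Ver}=0$ if pull-back does not give a dominant map.

**Previous results.** The computations of $\deg\mathrm{Ver}$ known to me concern rank 2. Attributions other than to the source paper of Pauly–Pham [PP] are from memory.

* For $g=2$ and $d=0$ the degree is $(p^3+2p)/3$ (Lange–Pauly, and Osserman building on Mochizuki; Laszlo–Pauly for $p=2,3$).
* In higher genus, Hoshi–Wakabayashi gave an upper bound. Kondo–Wakabayashi computed the degree for a *general* curve, and S. Zhang showed that it is a polynomial in $p$.
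* [PP] note that these formulas hold only for general curves. For arbitrary curves they use $\deg\mathrm{Ver}<p^{3g-3}$.

We determine the degree for **every rank, degree, characteristic and curve**.

Let $M$ be the Hermitian space with orthonormal basis $e_\lambda$, $\lambda\in\mathbb F_p^r$. For $\emptyset\ne I=\{i_1<\dots<i_k\}\subset\{1,\dots,r\}$, let $\Pi_I$ permute this basis by
$$(\lambda_{i_1},\dots,\lambda_{i_k})\mapsto(\lambda_{i_2},\dots,\lambda_{i_k},\lambda_{i_1}+1),$$
leaving the other entries fixed. Put $T_k=\sum_{|I|=k}\Pi_I$. These are the conserved quantities of a twisted $\mathfrak{gl}_p$ Heisenberg spin chain with $r$ sites.

**Theorem A.** *The matrices $T_1,\dots,T_r$ commute and are normal. Their joint eigenspaces are lines $\mathbb Cv$, and the coefficient $v_0$ of $e_0$ in $v$ is nonzero. If $T_rv=\tau_vv$, then*
$$\boxed{\ \deg\mathrm{Ver}=(-1)^{(r-1)(p-1)d}\;p^{-g}\sum_{\mathbb Cv}\tau_v^{\,pd}\left(\frac{\|v\|}{|v_0|}\right)^{2g-2}.\ }$$
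*In particular, the degree depends on $X$ only through $g$ and $p$.*

In rank 2 this reads
$$\deg\mathrm{Ver}=(-1)^{(p-1)d}p^{g-1}\Big(1+\sum_{j=1}^{p-1}(-1)^{jd}\big(1+\cos\tfrac{\pi j}{p}\big)^{1-g}\Big).\tag{1}$$
For $r=3$, $g=2$, $d=0$ it gives $p^2(3p^6+14p^4+287p^2-24)/280$.

**Theorem B.** *For each $r$ and $g$ there is $P_{r,g}\in\mathbb Q[t]$ such that, for $d=0$, we have $\deg\mathrm{Ver}=P_{r,g}(p)$ for all primes $p$ and all curves.*

Now take $p$ odd, rank 2 and trivial determinant. In [PP] the de Rham nilpotent cone is decomposed as $C_0\cup C_2\cup\dots\cup C_g$. On $C_0$ the $p$-curvature vanishes. At a general point of $C_k$ its kernel is $F^*L$ with $\deg L=1-k$. Let $N_k$ be the degree of the forgetful map $C_k\dashrightarrow SU_X(2,\mathcal O)$. Thus $N_0$ is given by (1).

**Theorem C.** *Put $\gamma_\ell=2^g\binom{2\ell+g-2}{2g-3}$. For every curve,*
$$\sum_{k=2}^gN_k\,z^{k-1}(1+z)^{2g-2k}=(1-z)^{2g-2}\sum_{\ell\ge1}\big(p^g\gamma_{p\ell}-N_0\gamma_\ell\big)z^\ell .$$
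*This determines every $N_k$. Both conjectures of [PP] hold: each component $C_{g,\theta}$ of $C_g$ is dominant, and*
$$(2p)^{3g-3}=2^{3g-3}N_0+\sum_{k=2}^g2^{2g-2k}N_k.$$

**Method.** We realize the degree as the constant term of a Segre class. After allowing a logarithmic pole at a moving point, these classes satisfy the rational quantum Knizhnik–Zamolodchikov (qKZ) equations. The equations and a torus localization determine the constant term.

I borrow several ideas: Weyl group actions on characteristic cycles (Ginzburg, Yun, Aluffi–Mihalcea–Schürmann–Su), the qKZ equations (Frenkel–Reshetikhin, Cherednik), and the relation of their asymptotics to norms of Bethe vectors (Tarasov–Varchenko). What is needed from these theories is proved below.

## 2. The matrices

The group $\widetilde W=S_r\ltimes\mathbb Z^r$ is generated by the simple transpositions $s_i$ and an element $\varrho$. The relations are those of $S_r$, together with $\varrho s_{i+1}=s_i\varrho$ and $\varrho^2s_1=s_{r-1}\varrho^2$. It acts transitively on $\mathbb F_p^r$, with $\varrho\lambda=(\lambda_2,\dots,\lambda_r,\lambda_1+1)$. Put
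$$P_ie_\lambda=e_{s_i\lambda},\qquad \Pi=T_r,\qquad R_i(u)=\frac{1+uP_i}{1+u}.$$
Expanding gives $R_i(u)R_i(-u)=1$ and
$$R_i(u)R_{i+1}(u+w)R_i(w)=R_{i+1}(w)R_i(u+w)R_{i+1}(u).$$
Hence, for variables $x=(x_1,\dots,x_r)$ and $\epsilon$, the formulas
$$s_i(x,m)=\big(s_ix,\ R_i(x_i-x_{i+1})m\big),\qquad \varrho(x,m)=\big((x_2,\dots,x_r,x_1+\epsilon),\ \Pi m\big)$$
define an action of $\widetilde W$. A translation $\nu\in\mathbb Z^r$ acts by $(x,m)\mapsto(x+\epsilon\nu,K_\nu(x;\epsilon)m)$.

Let $\iota$ be the substitution $(x,\epsilon)\mapsto(-x,-\epsilon)$. Then
$$K_{\nu+\nu'}(x;\epsilon)=K_\nu(x+\epsilon\nu';\epsilon)K_{\nu'}(x;\epsilon),\qquad K_\nu^{\mathsf T}\cdot\iota K_\nu=1.\tag{2}$$
The second identity holds because it holds for each factor $R_i$ and $\Pi^{\pm1}$.

At $\epsilon=0$ the unit translations give commuting matrices
$$K_i=R_i(x_{i+1}-x_i)\cdots R_{r-1}(x_r-x_i)\,\Pi\,R_1(x_1-x_i)\cdots R_{i-1}(x_{i-1}-x_i).$$
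Expand the numerator. For $I\ni i$, choose the term $1$ in the factor containing $x_j$ when $j\in I$, and the other term when $j\notin I$. The resulting permutation is $\Pi_I$. So the polynomial
$$T(u)=\sum_{I\ne\emptyset}\prod_{j\notin I}(x_j-u)\,\Pi_I$$
satisfies $T(x_i)=\prod_{j\ne i}(1+x_j-x_i)K_i$. By Lagrange interpolation,
$$T(u)=\sum_i\prod_{j\neq i}\frac{(x_j-u)(1+x_j-x_i)}{x_j-x_i}\,K_i.\tag{3}$$
At $x=0$ we have $T(u)=\sum_k(-u)^{r-k}T_k$. Put $O=\mathbb C[[x]]$ and $\mathbb K=\operatorname{Frac}O$.

**Lemma 1.** *The $T_k$ commute and are normal, and $e_0$ is a cyclic vector for the algebra they generate.*

*Proof.* For purely imaginary $x$ the $K_i$ are commuting unitary matrices. Commutativity and normality follow from (3) by letting $x\to0$.

At $\epsilon=0$ the group $\widetilde W$ acts semilinearly on $M\otimes O$, with translations acting by the $K_i$. Conjugation permutes the pairs $(x_i,K_i)$. By (3), $\widetilde W$ therefore commutes with the $\mathbb C$-algebra $\mathcal A$ generated by the coefficients of $T(u)$.

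Let $\mathcal N=O\mathcal Ae_0$. Since $S_r$ fixes $e_0$, we have $(s_i-1)\mathcal N\subset(x_i-x_{i+1})\mathcal N$. Also $K_i\mathcal N\subset\mathcal N$, since $K_i$ is a unit multiple of $T(x_i)$. Hence $\varrho\mathcal N\subset\mathcal N$. With $u=x_{i+1}-x_i$ we have
$$\varrho\cdot e_\lambda=e_{\varrho\lambda},\qquad (s_i-1)\cdot e_\lambda=\tfrac{u}{1+u}(e_{s_i\lambda}-e_\lambda).$$
So $e_\lambda\in\mathcal N$ implies $e_{\varrho\lambda},e_{s_i\lambda}\in\mathcal N$. Thus $\mathcal N=M\otimes O$. Now set $x=0$. ∎

Each joint eigenspace is therefore spanned by the orthogonal projection of $e_0$. This proves the first assertions of Theorem A.

By Hensel's lemma, the eigenvectors lift to a basis of joint eigenvectors $v$ of $\mathcal A$ in $M\otimes O$. Normalize them by $v_0=1$. Write
$$K_iv=\kappa_{v,i}v,\qquad \kappa_v^\nu=\prod_i\kappa_{v,i}^{\nu_i}.$$
By (3) the characters $\kappa_v$ of $\mathbb Z^r$ are distinct. Let $E_v$ be the spectral projector and put $H_v=1/(E_v)_{00}$. Then
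$$\kappa_{v,i}(0)=\tau_v,\qquad H_v(0)=\|v(0)\|^2.\tag{4}$$

By (2), there is a unique basis vector $v^*$ with $\iota\kappa_{v^*}=\kappa_v^{-1}$. The vector $\iota v^*$ is the left eigenvector corresponding to $v$, so $H_v=v^{\mathsf T}\iota v^*$. Write $\partial_\nu=\sum\nu_i\,\partial/\partial x_i$.

**Lemma 2.** *Over $\mathbb K[\epsilon]/(\epsilon^2)$ there are lifts $\tilde v$ of the $v$, with $\tilde v_0=1$, such that*
$$K_\nu(x;\epsilon)\,\tilde v(x)=\kappa_v^\nu\big(1+\epsilon\, l_v(\nu)+\epsilon\, q_v(\nu)\big)\,\tilde v(x+\epsilon\nu),$$
*where $l_v$ is a linear form and $q_v$ a quadratic form in $\nu$. Moreover*
$$l_v(\nu)-\iota l_{v^*}(\nu)=-\partial_\nu\log H_v.\tag{5}$$

*Proof.* Let $\Phi$ be the matrix with columns $v$, and write
$$\Phi(x+\epsilon\nu)^{-1}K_\nu\Phi(x)=\operatorname{diag}(\kappa_v^\nu)+\epsilon B_\nu .$$
For $v\ne w$, the cocycle identity (2), applied in both orders, gives
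$$(\kappa_v^\nu-\kappa_w^\nu)B^{vw}_{\nu'}=(\kappa_v^{\nu'}-\kappa_w^{\nu'})B^{vw}_\nu.$$
Thus $B_\nu^{vw}=c_{vw}(\kappa_w^\nu-\kappa_v^\nu)$ for some $c_{vw}\in\mathbb K$. Replacing $\Phi$ by $\Phi(1+\epsilon c)$ makes the cocycle diagonal. Rescale the columns so that $\tilde v_0=1$.

Write the diagonal entries as $\kappa_v^\nu(1+\epsilon b_v(\nu))$. Then (2) gives
$$b_v(\nu+\nu')-b_v(\nu)-b_v(\nu')=\partial_{\nu'}\log\kappa_v^\nu.$$
The right side is bilinear, so $b_v$ is a linear form plus a quadratic form.

Finally, pair $K_\nu\tilde v$ with $\iota(K_\nu\tilde v^*)$ and use $K_\nu^{\mathsf T}\iota K_\nu=1$. The coefficient of $\epsilon$ gives $b_v(\nu)-\iota b_{v^*}(\nu)+\partial_\nu\log H_v=0$. Its linear part is (5). ∎

## 3. Segre classes of connections with zero $p$-curvature

Let $\mathcal B$ and $\mathcal B'$ be the stacks of rank $r$ bundles on $X$ and $X'$. Both are smooth of dimension $r^2(g-1)$, with one component for each degree. The smooth stacks in this section are increasing unions of quotients $[U/\mathrm{GL}_n]$. On these we use Edidin–Graham Chow groups with complex coefficients, completed in the grading.

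A $t$-connection satisfies $\nabla(fa)=f\nabla a+t\,a\otimes df$. The pairs $(t,\nabla)$ on a given bundle form a vector space, and these spaces form a linear cone $\mathcal H\to\mathcal B$. Let $q:\mathbb P\mathcal H\to\mathcal B$ be its projectivization and $\zeta=c_1(\mathcal O(1))$.

The locus $t\ne0$ in $\mathbb P\mathcal H$ is the stack of connections. By Cartier descent, $E\mapsto(F^*E,\nabla^{\rm can})$ identifies $\mathcal B'$ with its closed substack $D$ of connections with zero $p$-curvature. Define
$$\sigma=q_*\big((1+\zeta)^{-1}\cap[\overline D]\big).\tag{6}$$
On the component of degree $pd$, the constant term of $\sigma$ is the degree $N$ of $F^*:\mathcal B'_d\to\mathcal B_{pd}$.

The homogeneous equations $\nabla_\partial^p=t^{p-1}\nabla_{\partial^p}$ hold on $\overline D$. So **the points of $\overline D$ with $t=0$ are nonzero nilpotent Higgs fields**, up to scalar.

### Adding a pole

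Let $\mathcal P$ be the stack of a point $z\in X$, a bundle $V$, and a full flag in $V|_z$. Equivalently, it classifies $z$ and a chain $(V_j)_{j\in\mathbb Z}$ with $V_r=V$ and $V_{j+r}=V_j(z)$, whose successive quotients have length one. Put $\xi_j=c_1(V_j/V_{j-1})$. Shifting the index by one is an automorphism $\varrho$ of $\mathcal P$.

For $1\le i<r$, forgetting $V_i$ and its translates is a $\mathbb P^1$-bundle
$$b:\mathcal P=\mathbb P(Q)\to\mathcal P_i,\qquad Q=V_{i+1}/V_{i-1}.$$

For $\lambda\in\mathbb F_p^r$, let $\mathcal H_\lambda\to\mathcal P$ be the cone of $t$-connections with a logarithmic pole at $z$ whose residue preserves the flag and equals $-t\lambda_j$ on $V_j/V_{j-1}$. Let $D_\lambda$ be the reduced locus of connections with zero $p$-curvature, and define $\sigma_\lambda$ as in (6). On $D_\lambda$ the residue satisfies $\mathrm{Res}^p=\mathrm{Res}$, so it is semisimple. We have the following properties.

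* **(a)** $D_0=D\times_{\mathcal B}\mathcal P$, so $\sigma_0$ is the pull-back of $\sigma$.
* **(b)** $\varrho$ induces a linear isomorphism $\mathcal H_\lambda\cong\mathcal H_{\varrho\lambda}$ taking $D_\lambda$ to $D_{\varrho\lambda}$. So $\varrho^*\sigma_{\varrho\lambda}=\sigma_\lambda$.
* **(c)** If $\lambda_i=\lambda_{i+1}$, the residue is scalar on $Q$. So $D_\lambda$ and $\sigma_\lambda$ are pulled back from $\mathcal P_i$.
* **(d)** If $\lambda_i\ne\lambda_{i+1}$, exchanging the two eigenlines in $Q$ gives $D_\lambda\cong D_{s_i\lambda}$ over $\mathcal P_i$.

By transitivity, every $D_\lambda$ has pure dimension $\dim\mathcal P$, and $\deg V\equiv\sum\lambda_j \pmod p$ on it.

The next lemma is the Laumon–Ginzburg bound. We include a proof valid in every characteristic.

**Lemma 3.** *The stack of points of $\mathcal P$ with a nilpotent logarithmic Higgs field $\phi$ whose residue strictly lowers the flag has dimension at most $\dim\mathcal P$.*

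*Proof.* Fix $z$ and a smooth chart $U\to\mathcal P_z$. By Serre duality, the locus pulls back to a closed subset of $T^*U$. Let $Z$ be a reduced irreducible component.

Over the generic point of $Z$, choose a full flag of subbundles of $V$ that $\phi$ strictly lowers. Spread it out over a smooth dense open $Z^\circ\subset Z$ on which its position relative to the flag at $z$ is constant.

The Kodaira–Spencer class of a tangent vector to $Z^\circ$ is then represented by a cocycle $a$ preserving both flags. Hence $\operatorname{tr}(\phi a)=0$, and the Liouville form vanishes on $Z^\circ$. So $Z^\circ$ is isotropic, and $\dim Z\le\dim U$. ∎

**Lemma 4.** *Suppose $\lambda_i\ne\lambda_{i+1}$. Write $\sigma_\lambda=A+\xi_{i+1}m$, with $A$ and $m$ pulled back from $\mathcal P_i$. Then*
$$\sigma_{s_i\lambda}=-A-\xi_im-m.$$

*Proof.* Let $\mathcal H^i\to\mathcal P_i$ be the cone of logarithmic $t$-connections preserving the partial flag. Let $\Gamma$ be the closure of the graph of (d) in $\mathbb P\mathcal H^i\times_{\mathcal P_i}\mathcal P\times_{\mathcal P_i}\mathcal P$. It is proper and birational over both $\overline D_\lambda$ and $\overline D_{s_i\lambda}$.

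On $\Gamma$ there are two lines $\ell,\ell'\subset Q$. Put $\delta=c_1(Q/\ell)-c_1(\ell')$. The map $\mathrm{Res}+t\lambda_i$ induces
$$\vartheta:Q/\ell\to\ell'\otimes\mathcal O(1).$$
Its composite with $\ell'\to Q/\ell$ is $(\lambda_i-\lambda_{i+1})t$. So the zero divisor $\Xi$ of $\vartheta$ has class $\zeta-\delta$ and dimension $\dim\mathcal P-1$. On $\Xi$ we have $t=0$ and $\mathrm{Res}|_Q=0$.

Let $Z$ be the image of $\Xi$ in $\mathbb P\mathcal H^i$. Its points are nilpotent Higgs fields whose residue strictly lowers *every* refinement of the partial flag. Lemma 3, after projectivizing, gives $\dim(Z\times_{\mathcal P_i}\mathcal P)\le\dim\mathcal P-1$. Hence $\dim Z<\dim\Xi$, and $[\Xi]$ pushes forward to zero in $\mathbb P\mathcal H^i$.

Let $f:\Gamma\to\mathcal P_i$ be the projection, and put $\alpha=(1+\zeta)^{-1}\cap[\Gamma]$. Then
$$f_*\alpha=b_*\sigma_\lambda=b_*\sigma_{s_i\lambda}=m.$$
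Since $\zeta$ comes from $\mathbb P\mathcal H^i$, we have $f_*((\zeta-\delta)\alpha)=0$. Also $f_*[\Gamma]=0$ for dimension reasons. Therefore
$$b_*(\xi_{i+1}\sigma_\lambda)-b_*(\xi_i\sigma_{s_i\lambda})=f_*(\delta\alpha)=f_*(\zeta\alpha)=-m.$$
Write $\sigma_{s_i\lambda}=A'+\xi_{i+1}m$. The left side is then $A+(\xi_i+\xi_{i+1})m+A'$, which gives the formula. ∎

### The qKZ equations

Represent each $\lambda_j$ in $\{0,\dots,p-1\}$. On components where $\sigma_\lambda$ can be nonzero, put $d=(\deg V-\sum\lambda_j)/p$ and
$$S_\lambda=(-1)^{\#\{i<j\,:\,\lambda_i<\lambda_j\}+(r-1)(\deg V-d)}\sigma_\lambda,\qquad S=\sum_\lambda S_\lambda e_\lambda .$$
The sign changes under $s_i$ when $\lambda_i\ne\lambda_{i+1}$. It is invariant under $\varrho$. Indeed, if $\lambda_1<p-1$, both terms of the exponent change by $r-1$ modulo 2. If $\lambda_1=p-1$, neither changes. Note that
$$S_0=(-1)^{(r-1)(p-1)d}\sigma.\tag{7}$$

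Consider a family of tuples of line bundles $\mathbf L=(L_1,\dots,L_r)$ with a marked point $z$. It maps to $\mathcal P$ by
$$V_j=\bigoplus_{i\le j}L_i\oplus\bigoplus_{i>j}L_i(-z).$$
Let $S(\mathbf L)$ be the pull-back of $S$. Here $\xi_i=c_1(L_i|_z)$, and $\varrho\mathbf L=(L_2,\dots,L_r,L_1(z))$.

**Proposition 5.** *With $\epsilon=z^*c_1(T_X)$,*
$$S\big(L_1(\nu_1z),\dots,L_r(\nu_rz)\big)=K_\nu(\xi;\epsilon)\,S(\mathbf L).$$

*Proof.* By (b), $S(\varrho\mathbf L)=\Pi S(\mathbf L)$.

The tuples $\mathbf L$ and $s_i\mathbf L$ have the same image in $\mathcal P_i$. So, in the notation of Lemma 4, $\sigma_\lambda(s_i\mathbf L)=A+\xi_im$. With $u=\xi_i-\xi_{i+1}$, that lemma gives
$$(1+u)\,\sigma_\lambda(s_i\mathbf L)=\sigma_\lambda(\mathbf L)-u\,\sigma_{s_i\lambda}(\mathbf L).$$
Together with the signs and (c), this says $S(s_i\mathbf L)=R_i(u)S(\mathbf L)$. Twisting $L_i$ by $z$ adds $\epsilon$ to $\xi_i$. These are therefore the generating transformations of §2. ∎

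### The boundary condition

Fix $o\in X$. The torus $\mathbb T=\mathbb G_m^r$ acts on $\bigoplus\mathcal O(\mu_io)$, giving a map $B\mathbb T\to\mathcal B$. Let $\sigma(\mu;x)\in O$ be the pull-back of $\sigma$. Dualization acts linearly on $t$-connections and preserves $D$, so
$$\sigma(-\mu;-x)=\sigma(\mu;x).\tag{8}$$
The *degree* of a rational function of $x$ means the total degree of its numerator minus that of its denominator.

**Lemma 6.** *The series $\sigma(\mu;x)$ is a rational function. It has negative degree if $\mu\notin p\mathbb Z^r$. The function $\sigma(0;x)-p^{rg}$ also has negative degree.*

*Proof.* Present a neighbourhood of the given bundle as $[U/\mathrm{GL}_n]$, and choose $u\in U$ above it. Then $\mathbb T\subset\mathrm{GL}_n$ fixes $u$. Let $U_0$ be the component of $U^{\mathbb T}$ containing $u$. It parametrizes sums of line bundles of degrees $\mu_i$.

Let $Y^\circ\subset Y$ be the pull-backs of $D\subset\overline D$ to $U$. Then $Y^\circ$ is smooth and $Y\to U$ is projective. The Edidin–Graham localization theorem writes $[Y]$ as a sum of homogeneous classes on the connected components $Z$ of $Y^{\mathbb T}$, after inverting nonzero linear forms in $x$. Only components over $U_0$ contribute at $u$.

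On such a $Z$, the class $\zeta$ is a linear form $w_Z(x)$ plus a nilpotent class. So the contribution of $Z$ to $\sigma(\mu;x)$ is a finite sum
$$\sum_j\frac{c_{Z,j}(x)}{(1+w_Z(x))^{j+1}},$$
with $c_{Z,j}$ rational and homogeneous of degree $j$. This has negative degree if $w_Z\ne0$.

If $w_Z=0$, then $Z$ consists of diagonal $t$-connections. A nonzero diagonal Higgs field is not nilpotent, so $Z\subset Y^\circ$. The union of these components is the base change to $U_0$ of
$$F^*:\operatorname{Pic}(X')^r\to\operatorname{Pic}(X)^r.$$
It is empty if $\mu\notin p\mathbb Z^r$. For $\mu=0$ it is finite and flat of degree $p^{rg}$ over $U_0$.

In the latter case, the contribution is $p^{rg}$ times the product of the nonzero tangent weights of $U$, divided by the same product for $Y^\circ$. As virtual representations, the two tangent spaces are $\mathfrak{gl}_n-R\Gamma(X,\operatorname{End}V)$ and $\mathfrak{gl}_n-R\Gamma(X',\operatorname{End}E)$. They agree by Riemann–Roch, since all summands of $V$ and $E$ have degree zero. ∎

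## 4. Proof of the degree formula

**Step 1: a fixed pole.** Let $J$ be the Jacobian of $X$. Over $J^r\times B\mathbb T$, take $z=o$. Let the $L_i$ be the Poincaré bundles normalized at $o$, twisted by $\mathcal O(\mu_io)$ and by the coordinate characters of $\mathbb T$.

Here $\xi=x$ and $\epsilon=0$. Expand $S$ at $\mu=0$ in the eigenbasis. Proposition 5 gives
$$S_0(\mu)=\sum_v\kappa_v^\mu\,\alpha_v,\qquad \alpha_v\in A^*(J^r)[[x]].\tag{9}$$
Let $a_v\in O$ be the $A^0(J^r)$-component of $\alpha_v$. By (8) and linear independence of characters,
$$\iota a_{v^*}=a_v.\tag{10}$$

**Step 2: a moving pole.** Over $X\times B\mathbb T$, let $z$ be the tautological point. Take $L_i=\mathcal O(\nu_i\Delta)$, where $\Delta\subset X\times X$ is the diagonal, again twisted by the coordinate characters. Work modulo numerical equivalence on $X$, and let $\omega$ be the point class. Then $\omega^2=0$ and $\epsilon=(2-2g)\omega$. We compute $S_0$ in two ways.

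First, write $S=\sum c_v\tilde v$ at $\nu=0$. Proposition 5 and Lemma 2 give
$$S_0=\sum_vc_v\kappa_v^\nu\big(1+\epsilon l_v(\nu)+\epsilon q_v(\nu)\big).$$

Second, $S_0$ is pulled back from $\mathcal B$, so it does not depend on the marked point. The present family is the pull-back of the family of Step 1, with $\mu=\nu$, along
$$j_\nu:X\to J^r,\qquad z\mapsto(\nu_i(z-o))_i,$$
with the $i$-th summand twisted by $\mathcal O(\nu_io)$ from the base. This twist replaces $x$ by $x+\nu\omega$.

By the theorem of the cube, the degree of the pull-back of a divisor class along $j_\nu$ is a quadratic form in $\nu$. Thus (9) gives
$$S_0=\sum_v\kappa_v^\nu\big(a_v+\omega\,\partial_\nu a_v+\omega\, q'_v(\nu)\big)$$
for some quadratic forms $q'_v$.

Distinct characters of $\mathbb Z^r$ are linearly independent over $\mathbb K[\nu]$. Comparing the two expressions gives $c_v\equiv a_v\pmod\omega$. The terms linear in $\nu$ then give
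$$\partial_\nu a_v=(2-2g)\,l_v(\nu)\,a_v.$$
Apply $\iota$ to this equation for $v^*$ and use (10). We get $-\partial_\nu a_v=(2-2g)\,\iota l_{v^*}(\nu)\,a_v$. Subtracting and using (5),
$$\partial_\nu a_v=(g-1)\,a_v\,\partial_\nu\log H_v.$$
Hence $a_v=C_vH_v^{g-1}$ with $C_v\in\mathbb C$, and
$$S_0(\mu;x)=\sum_vC_v\,\kappa_v^\mu\, H_v^{g-1}.\tag{11}$$

**Step 3: the constants.** All terms of (11) lie in a finite extension of $\mathbb C(x)$. Extend the valuation $-\deg$ to this field. The matrices $K_i$ are integral and reduce to $\Pi_{\{i\}}$. These reductions have simple joint spectrum, with eigenvectors
$$f_y=\sum_\lambda y^{-\lambda}e_\lambda,\qquad \Pi_{\{i\}}f_y=y_if_y,\qquad y_1^p=\dots=y_r^p=1.$$
So the tuples $(\kappa_{v,i})_i$ reduce bijectively to the tuples $y$; write $y_v$ for the reduction. By Lagrange interpolation, $E_v$ is integral and reduces to the projector onto $f_{y_v}$. In particular, $H_v$ reduces to $p^r$.

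For $\mu\in\{0,\dots,p-1\}^r$, Lemma 6 now gives
$$p^{r(g-1)}\sum_vC_v\,y_v^\mu=p^{rg}\delta_{\mu,0}.$$
By Fourier inversion, every $C_v$ equals 1.

Choose $\mu$ with $\sum\mu_i=pd$ and set $x=0$ in (11). By (4) and (7),
$$N=(-1)^{(r-1)(p-1)d}\sum_v\tau_v^{pd}\,\|v(0)\|^{2g-2}.$$

**Step 4: fixing the determinant.** Both stacks are generically $\mathbb G_m$-gerbes over the coarse moduli spaces, and $F^*$ is the identity on scalars. So $N$ is also the degree of the map of coarse spaces.

Factor this map through $U_X(r,pd)\times_{\operatorname{Pic}^{pd}X}\operatorname{Pic}^dX'$. The second map has degree $p^g$. The first is a map over $\operatorname{Pic}^dX'$ whose fibres are the maps $\mathrm{Ver}$. These are all isomorphic, by tensoring with line bundles. Hence $N=p^g\deg\mathrm{Ver}$, and Theorem A is proved. ∎

## 5. Examples and polynomiality

The $T_k$ preserve the span of each $S_r$-orbit of the vectors $f_y$. For example, $\Pi f_{y_1\dots y_r}=y_1f_{y_2\dots y_ry_1}$. So only matrices of size at most $r!$ occur. Put $h_v=p^r|v_0|^2/\|v\|^2$. A constant tuple $y$ gives $h_v=1$ and $\tau_v^p=1$.

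**Rank 2.** For $a\ne b$ the eigenvectors are $f_{ab}+\eta f_{ba}$ with $\eta^2=a/b$. They have $\tau_v=\eta b$ and $h_v=1+\operatorname{Re}\eta$. This gives (1).

For $d=0$ and $g=2$ we recover $(p^3+2p)/3$. For $p=2$ and any genus, the degree is $2^g$ when $d$ is even, and the map is not dominant when $d$ is odd.

**Rank 3.** The orbit of $(a,a,b)$ gives $h_v=|1+\eta+\eta^2|^2/3$ with $\eta^3=a/b$.

For distinct $y_i$, choose $\tau$ with $\tau^3=y_1y_2y_3$, and put $z_i=y_i/\tau$. The $\tau$-eigenspace of $\Pi$ has basis
$$A=f_{123}+z_1f_{231}+z_1z_2f_{312},\qquad B=f_{132}+z_1f_{321}+z_1z_3f_{213}.$$
With $\beta=1+z_2+z_1z_2$, we have $T_2A=\tau\beta B$ and $T_2B=\tau\bar\beta A$. The eigenvectors $A\pm(\beta/|\beta|)B$ satisfy
$$h_++h_-=\tfrac23|\beta|^2,\qquad h_+h_-=\frac{\prod_{i<j}|y_i-y_j|^2}{36|\beta|^2}.$$
This makes the formula explicit in every genus.

For $g=2$, the six eigenvectors of this orbit give
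$$\sum h_v^{-1}=\frac{1944-144\sum_{i<j}|y_i-y_j|^2}{\prod_{i<j}|y_i-y_j|^2}.$$
Summing the three orbit types over roots of unity gives, for $d=0$,
$$\deg\mathrm{Ver}=p^2\Big(1+\tfrac32(p^2-1)+\tfrac1{280}(p^2-1)(p^2-4)(3p^2+29)\Big).$$
This is the polynomial stated in §1. Its values at $p=2,3,5$ are $22$, $189$ and $5605$.

**Proof of Theorem B.** The case $r=1$ is trivial, so let $r\ge2$.

Over the semistable locus in degree zero, $\mathcal H$ embeds linearly in the vector bundle $\mathcal E$ of $t$-connections with a simple pole at $o$. This bundle is an extension of $\mathcal O$ by $H^0(\operatorname{End}V\otimes\Omega_X(o))$. On $\mathbb P\mathcal E$, the class $c(\mathcal E^\vee)/(1+\zeta)$ has bounded degree. Restricting to $V=\mathcal O^r$ shows that
$$\prod_{i\ne j}(1+x_i-x_j)^g\,\sigma(0;x)$$
is a polynomial. Its constant term is $N$.

Put $x_i=i/s$. Then $N$ is the coefficient of $s^{gr(r-1)}$ in
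$$\prod_{i\ne j}(s+i-j)^g\,\sum_vH_v^{g-1}.$$
The sum is a rational function of $s$, so we may compute it by diagonalizing the $K_i$ over $\mathbb C((s))$. Since $r(g-1)\ge g$, it suffices to show that each Taylor coefficient of $\sum_v(p^{-r}H_v)^{g-1}$ at $s=0$ is a polynomial in $p$ over $\mathbb Q$.

We have $K_i=B_i^{-1}\Pi_{\{i\}}A_i$, where $A_i,B_i\in1+s\,\mathbb Q[S_r][[s]]$ do not depend on $p$. The eigenvector deforming $f_y$ is $v=\sum_{y'\in S_ry}c_{y'}f_{y'}$, which we now normalize by $c_y=1$. It satisfies
$$y'_i\,(A_iv)_{y'}(B_iv)_y=y_i\,(A_iv)_y(B_iv)_{y'}.$$
Let $\eta_1,\dots,\eta_m$ be the distinct entries of $y$, and put $u_{ab}=\eta_a/(\eta_a-\eta_b)$. For $y'\ne y$, choose $i$ with $y'_i\ne y_i$ and solve order by order in $s$. Each Taylor coefficient of $c_{y'}$ is then a polynomial in the $u_{ab}$ over $\mathbb Q$, depending only on the pattern of equalities in $y$. The same holds for the coordinates $c^\vee_{y'}$ of the left eigenvector, and hence for
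$$p^{-r}H_v=\frac{\sum c_{y'}c^\vee_{y'}}{(\sum c_{y'})(\sum c^\vee_{y'})}.$$

It remains to show that the sum of a polynomial in the $u_{ab}$, over all $m$-tuples of distinct $p$-th roots of unity, is polynomial in $p$. The identities
$$u_{ma}=1-u_{am},\qquad u_{am}u_{bm}=u_{ba}u_{am}+u_{ab}u_{bm}$$
reduce to the case where $\eta_m$ occurs only through one power $u_{am}^n$. Summing this over $\eta_m$ gives
$$\sum_{\eta^p=1,\ \eta\ne1}(1-\eta)^{-n}-\sum_{b<m,\ b\ne a}u_{ab}^n.$$
The first term is polynomial in $p$, by Newton's identities for $(w^p-(w-1)^p)/p$. Induction on $m$ finishes the proof. ∎

## 6. Proof of Theorem C

Let $\mathcal M_{\rm dR}$ and $\mathcal M_{\rm Dol}$ be the stacks of stable flat $\mathrm{SL}_2$-bundles on $X$ and stable $\mathrm{SL}_2$-Higgs bundles on $X'$. Both are smooth of dimension $6g-6$. By [PP, §6.1], their nilpotent cones are the unions of the $C_k$, respectively $C'_k$, all of dimension $3g-3$. We compute the degree of one cycle in two ways.

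We use the localized Porteous class (Fulton, *Intersection Theory*, Ch. 14). A complex $A\to B$ of vector bundles with $\operatorname{rk}B-\operatorname{rk}A=n-1$ gives a class of codimension $n$ supported where $H^0\ne0$. This class refines $c_n(B-A)$. It is invariant under quasi-isomorphism and under twisting by line bundles, and it commutes with flat and Gysin pull-back.

Fix $\ell\ge1$ and let $L$ range over $J_\ell=\operatorname{Pic}^{-\ell}(X')$. The de Rham cohomology of $V\otimes F^*L^{-1}$ on $\mathcal M_{\rm dR}\times J_\ell$ is such a complex, with $n=4g-3$, because stability kills $H^2$. A nonzero horizontal map $F^*L\to V$ forces the $p$-curvature to be nilpotent. Pushing forward to $\mathcal M_{\rm dR}$ therefore gives a cycle
$$\Sigma_\ell=\sum_km_{\ell k}[C_k].$$

For the computations, recall that $c_n(B-A)$ is the coefficient of $\xi^{-1}$ at infinity in $e(B\otimes\xi)/e(A\otimes\xi)$. Here $e$ is the Euler class, and $\otimes\xi$ means twisting by a line bundle of class $\xi$. The Picard complex of a rank $a$ bundle, with Euler characteristic $\chi$ and twisted by $w$, has Euler class $w^\chi e^{-a\Theta/w}$ modulo numerical equivalence.

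**The degree of $\Sigma_\ell$.** A general $V$ is very stable, meaning that it has no nonzero nilpotent Higgs field. Compactify its trace-free connections to the space $\mathbb P^{3g-3}$ of trace-free $t$-connections. The de Rham complex extends to $\mathbb P^{3g-3}\times J_\ell$ as
$$R\Gamma(V\otimes F^*L^{-1})\to R\Gamma(V\otimes F^*L^{-1}\otimes\Omega_X)\otimes\mathcal O(1).$$
It has no $H^0$ at $t=0$, since a trace-free rank 2 Higgs field with a kernel is nilpotent. So the degree is the integral of $c_n$. As $F^*$ has degree $p^g$ on Picard varieties,
$$\sum_km_{\ell k}N_k=p^g\,[\xi^{-1}]\,\frac{(\xi+1)^{2p\ell+2g-2}}{\xi^{2p\ell-2g+2}}\Big(\frac2{\xi(\xi+1)}\Big)^g=p^g\gamma_{p\ell}.\tag{12}$$

**Passing to Higgs bundles.** The algebra of crystalline differential operators is Azumaya on $T^*X'$, and it is split on the zero section by $F_*\mathcal O_X$ (Bezrukavnikov–Mirković–Rumynin, Ogus–Vologodsky). This splitting extends to the formal neighbourhood, because the obstructions lie in coherent $H^2$ of a curve.

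The resulting Morita equivalence identifies the infinitesimal deformations of corresponding nilpotent objects. It sends $(L,0)$ to $F^*L$, and it preserves $R\mathrm{Hom}$ and the trace-zero condition. The determinant can be normalized by a unique infinitesimal square root, since $p$ is odd. This only translates $J_\ell$.

Thus the completed local rings of the two moduli stacks are identified, together with the complexes above. Hence $m_{\ell k}$ is also the multiplicity of $C'_k$ in the cycle defined by the Dolbeault cohomology of $E\otimes L^{-1}$.

**The multiplicities.** This last cycle is equivariant for scaling the Higgs field. At a fixed point where the reduced nilpotent cone is smooth, its class is $m_{\ell k}$ times the product of the normal weights.

At a very stable point $(E,0)$, all normal weights are 1. The residue computation in (12) gives $m_{\ell0}=\gamma_\ell$.

For $k=j+1\ge2$, take $E=L_0\oplus L_0^{-1}$ with $\deg L_0=-j$, and a Higgs field $\phi:L_0^{-1}\to L_0\otimes\Omega_{X'}$ with simple zeros. Suppose the kernels of a family of nilpotent fields tending to $\phi$ specialize to $L_0(-D)$. Then $\phi$ vanishes on $2D$, so $D=0$. Thus only one component passes through this point, and locally it is the smooth Białynicki-Birula cell.

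Its normal space is the positive-weight part of the deformation space. This consists of:

* $\mathbb H^1(L_0^{-2}\to\Omega_{X'})$, of weight 1 and dimension $2g-2-2j$;
* $H^0(L_0^{-2}\otimes\Omega_{X'})$, of weight 2 and dimension $g-1+2j$.

Give $L_0$ and $L_0^{-1}$ the weights 0 and 1. Integrating $c_n$ over $J_\ell$ gives
$$2^{g-1+2j}\,m_{\ell k}=2^g\operatorname{Res}_{\xi=0}\frac{(\xi+1)^{2g-2-2j}(\xi+2)^{\ell+j-1}}{\xi^{\ell-j+1}}\,d\xi .$$
The substitution $z=\xi/(\xi+2)$ turns this into
$$\sum_{\ell\ge1} m_{\ell k}z^\ell=z^{k-1}(1+z)^{2g-2k}(1-z)^{2-2g}.$$
Together with (12), this proves the identity in Theorem C. The identity is triangular in the $N_k$, so it determines them.

**The two conjectures.** We have
$$\sum_{\ell\ge1}\gamma_\ell z^\ell=\sum_{w^2=z}\Big(\frac{2w}{(1-w)^2}\Big)^{g-1},\qquad \sum_{\ell\ge1}\gamma_{p\ell} z^\ell=\frac1p\sum_{w^{2p}=z}\Big(\frac{2w}{(1-w)^2}\Big)^{g-1}.$$
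Letting $z\to1$ in the identity gives
$$\sum_{k=2}^g2^{2g-2k}N_k=2^{3g-3}(p^{3g-3}-N_0),$$
which is the conjectured relation.

Now put $c_m=(1-\cos\frac{\pi m}{2p})^{-1}$. Setting $z=-1$ and using (1) gives
$$N_g=2^{2g-1}p^{g-1}\Big(\sum_{m=1}^{2p-1}(-1)^{m-1}c_m^{\,g-1}-1\Big).$$
The $c_m$ are positive and decreasing, with $c_2\ge2$ and $c_1/c_2=4\cos^2\frac{\pi}{4p}>2$. So the alternating sum exceeds $c_1^{g-1}-c_2^{g-1}>1$, and $N_g>0$.

Tensoring by 2-torsion line bundles permutes the $2^{2g}$ components $C_{g,\theta}$ transitively. Each is therefore dominant, of degree $N_g/2^{2g}$. ∎

**Source.** [PP] C. Pauly and T. T. Pham, *Nonabelian Hodge theory in positive characteristic for rank-2 vector bundles over curves*, arXiv, November 2026.
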